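\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Fcal}{\mathcal F}

\title{A non-classical critical exponent for self-avoiding chains in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove, by an entropy method, that the surface critical exponent $\gamma_1$ of the self-avoiding chain of hard spheres in $\R^3$ is strictly larger than its mean-field value $1/2$. The same holds for the weakly self-avoiding chain at every strength of the repulsion. The result is a power-law lower bound, and no exponent is assumed to exist.
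\end{abstract}

\noindent\textbf{Mathematics Subject Classification.} Primary 82B41; Secondary 60K35.

\noindent\textbf{Keywords.} self-avoiding walk, hard-sphere chain, critical exponents, excess entropy

\section{Introduction}

We prove that a critical exponent of a three-dimensional self-avoiding polymer differs from its mean-field value. The exponent is $\gamma_1$, which governs the weight of chains attached to a wall. The polymer is a chain of unit steps in $\R^3$ whose vertices repel at short range. The repulsion may be a hard core, or it may be arbitrarily weak. The proof uses no expansion and no small parameter.

The rigorous renormalisation group of Brydges and Slade \cite{BS10} controls weakly self-avoiding walk in dimension four, where the effective repulsion tends to zero at large scales. It also produces non-classical exponents for walks with long-range steps, tuned to be just below their critical dimension \cite{Sla18}. For short-range models in dimension three there is no such control. We know of no published proof that a specified critical exponent of such a walk is non-classical.

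In place of a running coupling constant, we follow the mutual information between the past and the future of an infinite chain. We show that if this information grows more slowly than a logarithm, then at most scales the chain behaves as though it were freely jointed. In dimension three such a chain must run into itself, unless it is much more extended than a random walk.

\subsection{Background}

Let $c_n$ be the total weight of $n$-step self-avoiding walks, let $h_n$ be the weight of those that start on the boundary of a half-space and remain in it, and let $\mu=\lim c_n^{1/n}$. It is predicted that
\begin{equation}\label{e:exponents}
 c_n\approx \mu^n n^{\gamma-1},\qquad h_n\approx \mu^n n^{\gamma_1-1},
\end{equation}
and that the size of the walk is of order $n^\nu$. The exponents should depend only on the dimension. Their \emph{mean-field}, or classical, values are those of random walk: $\gamma=1$, $\gamma_1=1/2$, $\nu=1/2$.

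Hara and Slade \cite{HS92} proved that $\gamma=1$ and $\nu=1/2$ on $\Z^d$ for $d\ge5$. For $d=4$ and weak repulsion, the critical two-point function has Gaussian decay \cite{BS10} and the susceptibility has a logarithmic correction \cite{BBS15}. In the plane there has been recent progress on the honeycomb lattice, where exact identities are available \cite{OAI26}, and on counting bounds for the square lattice \cite{Lu26}.

In dimension three, numerical work gives $\nu\approx0.588$, $\gamma\approx1.157$ and $\gamma_1\approx0.678$; see \cite{CCG16} and its references. The walk on $\Z^3$ is known to be sub-ballistic \cite{DH13,APPP26}, and its displacement is at least a small power of $n$ \cite{Mad14}. These theorems are all consistent with mean-field behaviour.

\subsection{Self-avoiding chains and the main result}

Let $\sigma$ be the uniform law on the unit sphere of $\R^3$. Under the expectation $E_0$, let $\xi_1,\xi_2,\dots$ be independent with law $\sigma$. Put $X_0=0$ and $X_i-X_{i-1}=\xi_i$.

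Fix $a\in(0,1]$ and $g\in(0,\infty]$. A \emph{contact} is a pair $i<i'$ with $|X_i-X_{i'}|<a$. Let $U_n$ be $g$ times the number of contacts in $[0,n]$, with $\infty\cdot0=0$. The case $g=\infty$ is the chain of hard spheres of diameter $a$, and finite $g$ gives a weakly self-avoiding chain. For a unit vector $e$, define
\begin{equation}
 c_n=E_0\,e^{-U_n},\qquad
 h_n=E_0\big(e^{-U_n};\ X_i\cdot e\ge0\text{ for all }i\le n\big).
\end{equation}
Since $c_{n+n'}\le c_nc_{n'}$, the limit $\mu=\lim c_n^{1/n}$ exists and $c_n\ge\mu^n$. Also $\mu\ge1/4$, because a chain with $\xi_i\cdot e\ge1/2$ for all $i$ has no contacts. Our main result is the following.

\begin{theorem}\label{t:main}
For every $a\in(0,1]$ and $g\in(0,\infty]$ there is $\epsilon>0$ such that, for all sufficiently large $n$,
\begin{equation}\label{e:main}
 \sum_{k=0}^n h_k\mu^{-k}\ \ge\ n^{1/2+\epsilon}.
\end{equation}
\end{theorem}

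For $g=0$ the sum is of order $n^{1/2}$, by the Sparre Andersen theorem. Thus $\gamma_1>1/2$ if $\gamma_1$ exists in the sense of \eqref{e:exponents}.

We deduce Theorem~\ref{t:main} from a statement about the chain in the full space. Let $Q_n$ be the law with density $e^{-U_n}/c_n$ with respect to $\sigma^n$, and let $R_n=\max_{0\le i\le n}|X_i|$.

\begin{theorem}\label{t:bulk}
For every $\theta<2/3$ there is $\eta=\eta(\theta,a,g)>0$ such that, for each sufficiently large $n$,
\begin{equation}
 c_n\ge n^\eta\mu^n\qquad\text{or}\qquad E_{Q_n}R_n\ge n^\theta .
\end{equation}
\end{theorem}

These theorems fall short of the principal conjectures. We do not prove $\gamma>1$ or $\nu>1/2$ separately, and $\epsilon$ is not explicit. The proof uses the connectedness of the rotation group, so it does not cover lattice models.

Several ingredients are borrowed. Section~\ref{s:half} uses the decomposition of Hammersley and Welsh \cite{HW62} and an iteration in the manner of Simon \cite{Sim80}. The function $\Ecal$ of Section~\ref{s:infinite} is a form of the excess entropy \cite{CF03}. Lemma~\ref{l:beta} adapts the entropy criterion for the Liouville property \cite{KV83,BDKY15}, and Lemma~\ref{l:zeroone} is related to common information \cite{GK73}. The selection of scales in Lemma~\ref{l:good} is the argument of Pliss \cite{Pli72}. The overall plan for producing a contact follows the second moment method for intersections of random walks \cite{Law91}.

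We write $D(\cdot\|\cdot)$ for relative entropy, $I(\cdot\,;\cdot\mid\cdot)$ for conditional mutual information, and $\|\cdot\|\in[0,1]$ for total variation distance. The chain rule, data processing and Pinsker's inequality are used freely; see \cite{Gra11}.

\section{From the half-space to the full space}\label{s:half}

The first step is to deduce Theorem~\ref{t:main} from Theorem~\ref{t:bulk}. We use only the fact that the weight of a chain is at most the product of the weights of its consecutive pieces.

Let $\eta$ correspond to $\theta=3/5$, and put $\epsilon=\min(\eta/4,1/20)$. Write $H_n$ for the sum in \eqref{e:main}, and suppose that $H_n<n^{1/2+\epsilon}$ for some large $n$.

Cutting at a lowest vertex gives $c_k\le\sum_i h_ih_{k-i}$, so
\begin{equation}\label{e:HW}
 \sum_{k\le n}c_k\mu^{-k}\le H_n^2 .
\end{equation}
Hence there is $M\in[n/2,n]$ with $c_M\mu^{-M}\le2n^{2\epsilon}<M^\eta$.

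For $y>0$, let
\[
 \pi(y)=\sum_{k\le n}\mu^{-k}E_0\big(e^{-U_k};\ k\text{ is the first time with }X_k\cdot e>y\big).
\]
A given chain contributes only if it ends at a highest vertex, and then for a set of $y$ of length at most one. By reversal, $\int_0^\infty\pi(y)\,dy\le H_n$. Choose $y\le2H_n$ with $\pi(y)\le1/2$.

A chain whose height exceeds $q(y+1)$ can be cut into $q$ successive first-passage pieces and a remainder. By \eqref{e:HW} and $c_M\ge\mu^M$,
\[
 Q_M\big(\max_i X_i\cdot e>q(y+1)\big)\le2^{-q}H_n^2 .
\]
Take $q=\lceil3\log_2n\rceil$ and apply this in the six coordinate directions. Since $R_M\le M$, we obtain $E_{Q_M}R_M=O(H_n\log n)<M^{3/5}$. This contradicts Theorem~\ref{t:bulk} at length $M$.

It remains to prove Theorem~\ref{t:bulk}.

\section{The infinite chain}\label{s:infinite}

Next we pass to a stationary chain, in which $c_n\mu^{-n}$ bounds both the memory and the number of long-range contacts.

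\subsection{Excess entropy}

For a two-sided sequence of steps, with $X_0=0$, write
\[
 \xi_{(s,t]}=(\xi_i)_{s<i\le t},\qquad X_{[s,t]}=(X_i)_{s\le i\le t},
\]
and let $\Fcal_t$ be the $\sigma$-field generated by $(\xi_i)_{i\le t}$.

\begin{prop}\label{p:infinite}
There is a law $\Pb$ on two-sided chains, invariant under shifts of the steps, rotations, and the reversal $X_i\mapsto X_{-i}$, and there is a concave nondecreasing function $\Ecal$ with $\Ecal(0)=0$, such that for $0\le q\le n$,
\begin{gather}
 \Ecal(n)+D(\Pb_n\|Q_n)=\log(c_n\mu^{-n}),\label{e:E1}\\
 I(\Fcal_0;\xi_{(q,n]}\mid\xi_{(0,q]})
 +g\sum_{i<0,\ q<i'\le n}\Pb(|X_i-X_{i'}|<a)\ \le\ \Ecal(n)-\Ecal(q).\label{e:E2}
\end{gather}
Here $\Pb_n$ is the law of $\xi_{(0,n]}$.
\end{prop}

\begin{proof}
For a law $Q$ on $n$ steps, let
\[
 F(Q)=D(Q\|\sigma^n)+E_QU_n=D(Q\|Q_n)-\log c_n .
\]
This functional is nonnegative, convex and weakly lower semicontinuous. It is also superadditive over disjoint blocks of steps.

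Let $\bar Q_{M,n}$ be the average of the $M-n+1$ marginals of $Q_M$ on $n$ consecutive steps. Sorting these blocks by their position modulo $n$ gives
\[
 (M-n+1)F(\bar Q_{M,n})\le nF(Q_M)\le-nM\log\mu .
\]
Along a subsequence of $M$, the laws $\bar Q_{M,n}$ converge for all $n$ to the marginals of a law $\Pb$ with the stated symmetries. Then $\Ecal(n)=-n\log\mu-F(\Pb_n)$ is nonnegative and satisfies \eqref{e:E1}.

By the chain rule,
\[
 \Ecal(p+q)+\Ecal(n)-\Ecal(q)-\Ecal(p+n)
\]
equals the left side of \eqref{e:E2} with the past truncated to $p$ steps. In particular it is nonnegative, so $\Ecal$ is concave. A nonnegative concave function on the nonnegative integers is nondecreasing. Therefore $\Ecal(p+q)\le\Ecal(p+n)$, and \eqref{e:E2} follows on letting $p\to\infty$.
\end{proof}

\subsection{A random scale}

Suppose that Theorem~\ref{t:bulk} fails for some $\theta$. Then, along a sequence $n\to\infty$, we have $\log(c_n\mu^{-n})=o(\log n)$ and $E_{Q_n}R_n<n^\theta$.

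For any event $B$,
\[
 \Pb_n(B)\log\frac1{Q_n(B)}\le D(\Pb_n\|Q_n)+\log2 .
\]
With Markov's inequality and \eqref{e:E1}, this gives $\Pb(R_n>n^{\theta+\delta})\to0$ for each $\delta>0$. Let $N=2^J$ be the largest power of two not exceeding $n/2$. After a small increase of $\theta$, keeping $0<\theta<2/3$, we have along this sequence
\begin{equation}\label{e:hyp}
 \Ecal(N)=o(\log N),\qquad \Pb\Big(\max_{|i|\le N}|X_i|\le N^\theta\Big)\to1 .
\end{equation}
We assume \eqref{e:hyp} for the rest of the paper and derive a contradiction.

Choose a \emph{scale} $j$ uniformly from $\{1,\dots,J\}$, independently of the chain, and put $m=2^j$. The symbols $\PP$ and $\EE$ include the average over $j$, while $\Pb$ and $\Eb$ refer to a fixed scale. All auxiliary random times are independent of the chain.

The letters $K,K',K_0$ denote powers of two, and $o(1)$ refers to $N\to\infty$ with all other parameters fixed. We omit the boundedly many scales at which expressions such as $m/K$ are smaller than a given constant; they have probability $o(1)$.

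Concavity gives $\Ecal(KN)\le K\Ecal(N)$. Hence, by telescoping,
\begin{equation}\label{e:flat}
 \EE\big(\Ecal(Km)-\Ecal(m/K)\big)=o(1)\qquad\text{for every }K .
\end{equation}
By \eqref{e:E2}, contacts between times at distance of order $m$ are therefore unlikely in a window of length of order $m$. We will show that they have probability bounded below.

\section{Free joints}\label{s:joints}

In this section we prove that, after a short gap, the future can be rotated about the present position without noticeably changing the law of the chain.

\begin{prop}\label{p:joint}
Let $\lambda$ be the conditional law of $X_{[m/K,Km]}$ given $\Fcal_0$, and let
\[
 \Delta_K(m)=\Eb\sup_{O\in SO(3)}\|O\lambda-\lambda\| .
\]
Then $\EE\,\Delta_K(m)=o(1)$ for every $K\ge2$.
\end{prop}

We record an elementary formula. The sum of two independent uniformly oriented vectors of lengths $\ell_1,\ell_2$ has density
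\begin{equation}\label{e:two}
 (8\pi\ell_1\ell_2|x|)^{-1}\qquad\text{on}\quad|\ell_1-\ell_2|<|x|<\ell_1+\ell_2 .
\end{equation}
The average of $|x|^{-1}$ over any sphere of radius $\ell_3$ is at most $\ell_3^{-1}$. So the sum of three such vectors has density at most
\begin{equation}\label{e:three}
 (8\pi\ell_1\ell_2\ell_3)^{-1}.
\end{equation}

\subsection{Two lemmas on information}

The first lemma bounds the influence of individual steps on distant positions.

\begin{lemma}\label{l:beta}
Fix $M\ge4$ and let $\beta(k)=I(\xi_1;X_{[k,k+M]}\mid\Fcal_0)$. For $0<t<b$,
\begin{equation}\label{e:chain}
 I(\xi_{(0,t]};X_{[b,b+M]}\mid\Fcal_0)=\sum_{b-t<k\le b}\beta(k).
\end{equation}
Moreover $\sum_{k=4}^M\beta(k)\le3\log M+2\Ecal(M)+C$, with $C$ independent of $M$.
\end{lemma}

\begin{proof}
Given $\Fcal_u$, positions relative to $X_0$ and positions relative to $X_u$ determine each other. So \eqref{e:chain} follows from the chain rule and stationarity.

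Put $Z=\xi_{(M,2M]}$. By \eqref{e:chain}, the sum to be bounded equals
\[
 I(\xi_{(0,M-3]};Z\mid\Fcal_0)+I(\xi_{(0,M-3]};X_M\mid\Fcal_0,Z).
\]
The first term is at most $I(\Fcal_M;Z)\le\Ecal(M)$, by \eqref{e:E2} with $q=0$.

The second term is at most the mean relative entropy of the law of $X_M$ given $(\Fcal_{M-3},Z)$, with respect to the uniform law on the ball of radius $M$. By \eqref{e:three} and data processing, this is at most
\[
 3\log M+D(\Pb_3\|\sigma^3)+I(\xi_{(M-3,M]};\Fcal_{M-3},Z).
\]
The last term is at most $I(\xi_{(M-3,M]};\Fcal_{M-3})+I(\Fcal_M;Z)\le\Ecal(3)+\Ecal(M)$.
\end{proof}

The second lemma says that two variables with finite mutual information cannot agree on an orientation.

\begin{lemma}\label{l:zeroone}
Let $P,T$ take values in compact metric spaces on which $SO(3)$ acts continuously. Suppose that their joint law is invariant and that $I(P;T)<\infty$. Let $\lambda_P$ be the law of $T$ given $P$, and let $P^*$ be a conditionally independent copy of $P$ given $T$. Then
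\[
 \Eb\sup_{O}\|O\lambda_P-\lambda_P\|\le8\,\Eb\|\lambda_P-\lambda_{P^*}\| .
\]
\end{lemma}

\begin{proof}
By averaging over Haar measure, we may take both $\lambda_p$ and the conditional law $\psi_t$ of $P$ given $T=t$ to be equivariant. Then
\[
 f(p)=\iint\|\lambda_p-\lambda_{p^*}\|\,\psi_t(dp^*)\,\lambda_p(dt)
\]
is rotation invariant, and $\Eb f(P)=\Eb\|\lambda_P-\lambda_{P^*}\|$.

Fix $p$ and put $d(O)=\|\lambda_{Op}-\lambda_p\|$. For every $p^*$,
\[
 d(O)\le\|\lambda_{Op}-\lambda_{p^*}\|+\|\lambda_p-\lambda_{p^*}\| .
\]
Integrate this against $\psi_t(dp^*)\,(\lambda_p\wedge\lambda_{Op})(dt)$, which has mass $1-d(O)$. The result is
\begin{equation}\label{e:gap}
 d(O)\,(1-d(O))\le2f(p).
\end{equation}

Since $I(P;T)<\infty$, for almost every $p$ the measure $\lambda_p$ has a density with respect to the invariant law of $T$. Rotations act continuously on $L^1$, so $d$ is continuous, and it vanishes at the identity.

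If $f(p)<1/8$, then \eqref{e:gap} excludes the value $d=1/2$. As $SO(3)$ is connected, $d<1/2$ everywhere, and \eqref{e:gap} gives $d\le4f(p)$. If $f(p)\ge1/8$, then $d\le8f(p)$ trivially.
\end{proof}

\subsection{Proof of Proposition~\ref{p:joint}}

Take $K'\ge4K$, and put $s=m/K'$, $L=Km$ and $M=KN$. Divide $(m/2K,m/K]$ into intervals of length $2s$, and let $(b-2s,b]$ be one on which the sum of $\beta$ is smallest. Let
\[
 P=(\xi_i)_{i\le0},\qquad S=X_{[s,2s]},\qquad T'=X_{[s,L]},\qquad T=X_{[b,L]} .
\]
We estimate three mutual informations.

The intervals $(m/2K,m/K]$ are disjoint for different scales. So Lemma~\ref{l:beta} shows that $I_1=I(\xi_{(0,2s]};T\mid P)$ satisfies
\begin{equation}\label{e:I1}
 \EE I_1\le12K/K'+o(1).
\end{equation}

The variable $S$ consists of $\xi_{(s,2s]}$ and the $\Fcal_s$-measurable variable $X_s$. Therefore \eqref{e:E2} gives
\begin{equation}\label{e:I2}
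 I_2=I(\Fcal_{2s};\xi_{(2s,L]}\mid S)\le I(\Fcal_s;\xi_{(2s,L]}\mid\xi_{(s,2s]})\le\Ecal(L)-\Ecal(s),
\end{equation}
and $\EE I_2=o(1)$ by \eqref{e:flat}.

Finally, let $\Psi(k)=I(P;X_{[k,2k]})\in[0,\Ecal(2k)]$. We have $I(P;T')\le\Psi(s)+I_2$. We also have $I(P;T)\ge\Psi(L/2)$, because $b\le L/2$. Thus
\begin{equation}\label{e:I3}
 I_3=I(P;T'\mid T)\le\Psi(s)-\Psi(L/2)+I_2 .
\end{equation}
The average over $j$ telescopes, so $\EE I_3=o(1)$.

Let $\lambda_P$ and $\lambda'_S$ be the laws of $T$ given $P$ and given $S$. Compare each of them with the law of $T$ given $\Fcal_{2s}$. By Pinsker's inequality,
\[
 \Eb\|\lambda_P-\lambda'_S\|\le\sqrt{I_1}+\sqrt{I_2}.
\]
Sample $P^*$ from the law of $P$ given $T$, independently of the chain given $T$. The laws of $(P^*,T')$ and $(P,T')$ differ by at most $\sqrt{I_3}$, and $S$ is a function of $T'$. So the last display holds for $P^*$ with an extra term $\sqrt{I_3}$. By the triangle inequality,
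\[
 \Eb\|\lambda_P-\lambda_{P^*}\|\le2\sqrt{I_1}+2\sqrt{I_2}+\sqrt{I_3}.
\]
Apply Lemma~\ref{l:zeroone}, and note that $X_{[m/K,Km]}$ is part of $T$. This gives
\[
 \EE\,\Delta_K(m)\le16\sqrt{12K/K'}+o(1).
\]
Since $K'$ is arbitrary, the proposition follows. \qed

\subsection{Several joints}

\begin{definition}\label{d:joints}
Let $t_0<\dots<t_k\le t_0+Km$ be times with consecutive gaps at least $m/K$. We call them \emph{joints}. The \emph{links} are the vectors $Y_l=X_{t_l}-X_{t_{l-1}}$. The \emph{past} is $(\xi_i)_{i\le t_0}$. The \emph{tail} is the family $X_i-X_{t_k}$, for $t_k+m/K\le i\le t_0+Km$. The past, links and tail together are the \emph{data}. Let $\Pb^*$ be the law of the data after each link is given an independent uniform rotation, with the past and the tail left unchanged.
\end{definition}

\begin{cor}\label{c:joints}
The laws of the data under $\Pb$ and $\Pb^*$ differ by at most $2K^2\Delta_K(m)$. Consequently, if $w\le t_0$ and $i$ is either $t_k$ or a time in the tail, then
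\begin{equation}\label{e:link}
 \Pb\big(\max_l|Y_l|>A|X_i-X_w|\big)\le A^{-2}+2K^2\Delta_K(m).
\end{equation}
\end{cor}

\begin{proof}
Rotating everything after one joint changes the law of the data by at most $\Delta_K(m)$. To rotate only $Y_l$ by $O$, rotate by $O$ after $t_{l-1}$ and by $O^{-1}$ after $t_l$. There are at most $K^2$ links, so the first claim follows.

For \eqref{e:link}, work under $\Pb^*$ and condition on everything except the direction of a longest link. A ball of radius $\ell/A$ contains at most a fraction $A^{-2}$ of a sphere of radius $\ell$.
\end{proof}

\section{The local size of the chain}\label{s:size}

We now introduce a measure of size that is monotone in the scale and is comparable with the lengths of links. The diameter is unsuitable, because it may be determined by very few vertices.

\begin{definition}
Let $r_j(t)$ be the least $r\ge1$ such that
\[
 \#\{i:\ |i-t|\le k,\ |X_i-X_t|>r\}\le k/2\qquad\text{for all }1\le k\le2^j .
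\]
\end{definition}

Then $r_0=1$, and $r_j\le2^j$ is nondecreasing in $j$. By stationarity and telescoping, for fixed $k$,
\begin{equation}\label{e:doubling}
 \EE\log_2\big(r_{j+k}(t)/r_{j-k}(t)\big)\le2k+o(1).
\end{equation}

\begin{lemma}\label{l:somelink}
For each $\epsilon>0$ there is an integer $L$ with the following property. For every $j$ and $w$ there are random times $u_k,v_k$, $|k|\le L$, within distance $(L+2)2^j$ of $w$, such that
\[
 \Pb\Big(r_j(w)>2\max_{|k|\le L}|X_{u_k}-X_{v_k}|\Big)\le\epsilon .
\]
Each pair $u_k,v_k$ consists of two independent uniform points of an interval of $3\cdot2^j$ integers.
\end{lemma}

\begin{proof}
By stationarity we may take $w$ uniform in $[0,m)$, where $m=2^j$. Let $I_k=[(k-1)m,(k+2)m)$, and choose all the $u_k,v_k$ independently and uniformly in their $I_k$.

Fix $\delta<1/3$. Let $q_k$ be the least $q$ such that at most a fraction $\delta$ of the pairs $(u,v)\in I_k^2$ have $|X_u-X_v|>q$. Given the chain, $|X_{u_k}-X_{v_k}|\ge q_k$ with probability at least $\delta$.

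There is $c\in I_0$ such that $B=\{i\in I_0:|X_i-X_c|>q_0\}$ has at most $3\delta m$ elements. Two consecutive times lie outside $B$, so $2q_0\ge1$. If $w\notin B$ and $|B\cap[w-k,w+k]|\le k/2$ for all $1\le k\le m$, then $r_j(w)\le2q_0$. By the Hardy--Littlewood maximal inequality, this fails with probability at most $C\delta$.

Call an index $k$ \emph{high} if fewer than $n$ indices $k'$ with $|k'-k|\le L$ have $q_{k'}\ge q_k$. Among any $L$ consecutive indices fewer than $n$ are high, as one sees by considering the high index with the smallest $q_k$. By stationarity, $0$ is high with probability at most $n/L$.

The probability in the lemma is therefore at most $C\delta+n/L+(1-\delta)^n$. Choose $\delta$, then $n$, then $L$.
\end{proof}

\begin{prop}\label{p:size}
For every $K$ and $\epsilon>0$ there is $A$ such that the following holds. Let $u,v,w$ be times, possibly random and depending on $N$ and $j$, at mutual distances at most $Km$. Then each of the following fails with $\PP$-probability at most $\epsilon+o(1)$:
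\begin{enumerate}
\item[(i)] $|X_v-X_u|\le A\,r_j(w)$;
\item[(ii)] $r_j(u)\le A\,r_j(w)$;
\item[(iii)] $r_j(w)\le A|X_v-X_u|$, provided that $|v-u|\ge m/K$.
\end{enumerate}
For any fixed $k$, the same statements hold at scale $j-k$, with the same $A$.
\end{prop}

\begin{proof}
The last sentence holds because the laws of $j$ and $j-k$ differ by $o(1)$. In the proof, $V\lesssim V'$ means that $V\le AV'$ outside an event of arbitrarily small probability, for suitable $A$ and large $N$.

(i) By the triangle inequality and reversal, it suffices to bound $|X_v-X_w|$ for $v\ge w$. Passing through $X_{v+m}$ reduces this further to a bound on $|X_v-X_u|$ when
\[
 w\le u\le v-m,\qquad v\le w+(K+1)m .
\]
Choose a constant $k_0$ so that $k=2^{k_0}m\ge4(K+2)m$. Apply \eqref{e:link}, with a larger $K$ and with joints $u,v$, to each of the $3k/4$ times $i\in(w+k/4,w+k]$. By Markov's inequality, with probability at least $1-3A^{-2}-o(1)$, more than $k/2$ of these times satisfy $|X_i-X_w|\ge|X_v-X_u|/A$. In that case $r_{j+k_0}(w)\ge|X_v-X_u|/A$. Now use \eqref{e:doubling}.

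(ii) Apply Lemma~\ref{l:somelink} at $u$, and then apply (i) to each of the finitely many pairs $u_k,v_k$.

(iii) Say $u<v$, and let $w'$ be an integer nearest to their midpoint. Apply Lemma~\ref{l:somelink} at $w'$ and at scale $j-k_0$, with the constant $k_0$ so large that all $u_k,v_k$ lie in the middle half of $[u,v]$. For large $K'$, all the differences $|u_k-v_k|$ exceed $m/K'$ with probability close to one. Then \eqref{e:link}, with joints $u_k,v_k$, gives $|X_{u_k}-X_{v_k}|\lesssim|X_v-X_u|$. Together with (ii) and \eqref{e:doubling}, this bounds each term in the sequence
\[
 r_j(w),\quad r_j(w'),\quad r_{j-k_0}(w'),\quad \max_k|X_{u_k}-X_{v_k}|,\quad |X_v-X_u|
\]
by a constant multiple of the next, outside an event of probability at most $\epsilon+o(1)$.
\end{proof}

\section{Counting coincidences}\label{s:count}

To make two pieces of the chain collide, we need the differences $X_{i'}-X_i$ between them to fill a positive fraction of the available volume. We prove this by bounding the number of pairs $(i,i')$ that have nearly the same difference. The condition $\theta<2/3$ enters here.

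Fix $\theta'\in(\theta,2/3)$, and put
\[
 \kappa=(2-3\theta')/4,\qquad p=(\theta'-\theta)/4 .
\]
Choose $\Lambda$ so large that
\begin{equation}\label{e:Lambda}
 \sum_{i\le2n/\Lambda}\binom ni4^i\le2^{\kappa n}\qquad\text{for all }n\ge0 .
\end{equation}

\subsection{Regular scales and good times}

An \emph{$l$-block} is an interval of integers of the form $[k2^l,(k+1)2^l)$. Let $B_l(t)$ be the $l$-block containing $t$.

Let $K_0\ge16$ and $A_0$ be constants. For a time $t$ and a scale $l$ with $2^l\ge K_0$, put $s=2^l/K_0$. Consider the seven joints $t+ks$, $|k|\le3$, and their data, as in Definition~\ref{d:joints} with $m=2^l$ and $K=K_0$.

Let $G_l$ be the set of data on which $d\Pb\le2\,d\Pb^*$. On its complement $\Pb\le2(\Pb-\Pb^*)$. So Corollary~\ref{c:joints} gives
\begin{equation}\label{e:G}
 \Pb(G_l^c)\le4K_0^2\Delta_{K_0}(2^l).
\end{equation}

\begin{definition}
(a) \emph{Regular scales.} The scale $l$ is regular for $t$ if $2^l\ge K_0$ and the following hold:
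\begin{itemize}
\item $[t-4s,t+4s]\subset B_l(t)$;
\item the data lie in $G_l$, both for the chain and for the chain reversed about $t$;
\item each of the six links has length at least $r_l(t)/A_0$.
\end{itemize}
(b) \emph{Good times.} The time $t$ is $j$-good if, for every $0\le l\le j$,
\begin{equation}\label{e:good}
 r_l(t)\ge2^{-\theta'(j-l)}r_j(t),
\end{equation}
and at most $(j-l)/\Lambda$ of the scales in $[l,j)$ are irregular for $t$.
\end{definition}

\begin{lemma}\label{l:good}
The constants $K_0,A_0$ can be chosen so that, for large $N$, a uniform time $t\in[0,N)$ is $j$-good with $\PP$-probability at least $p$.
\end{lemma}

\begin{proof}
Choose $K_0$ large and then $A_0$ large. By \eqref{e:G} and Propositions~\ref{p:joint} and~\ref{p:size}(iii), the expected fraction of irregular scales in $[0,J)$ is then as small as we wish. So we can arrange that, with probability at least $3/4$, there are at most $2pJ/\Lambda$ of them. By \eqref{e:hyp}, with probability at least $1/2$ we also have $r_J(t)\le N^\theta$.

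On this event consider
\[
 b_l=\theta'l-\log_2r_l(t)-\Lambda\,\#\{l'<l:\ l'\text{ is irregular for }t\}.
\]
We have $b_0=0$, $b_J\ge2pJ$ and $b_{l+1}-b_l\le1$. Hence at least $2pJ$ indices $j$ satisfy $b_j\ge b_l$ for all $l\le j$. At each such index, $t$ is $j$-good.
\end{proof}

We fix these values of $K_0$ and $A_0$.

\subsection{The multiplicity of a difference}

Partition $\R^3$ into cubes of side $a/2$. Each cube has diameter less than $a$. For times $t,t'$, let $n_l=n_l(t,t')$ be the number of pairs $(i,i')\in B_l(t)\times B_l(t')$ for which $X_{i'}-X_i$ lies in the same cube as $X_{t'}-X_t$. Put $\rho_l=\min(r_l(t),r_l(t'))$.

\begin{prop}\label{p:count}
There is a constant $C$ such that the following holds for every $j$ and every $A\ge1$. If $t<t'$ are independent and uniform in two distinct $j$-blocks, then
\[
 \Pb\big(t\text{ and }t'\text{ are $j$-good, and }n_j>CA^2\,4^j\rho_j^{-3}\big)\le C/A .
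\]
\end{prop}

\begin{proof}
Let $S$ be the set of scales $l<j$ that are irregular for $t$ or for $t'$. We control the growth of $n_l$ additively outside $S$ and multiplicatively on $S$.

\emph{Regular scales.} A pair counted in $n_{l+1}-n_l$ has $i'\notin B_l(t')$ or $i\notin B_l(t)$. Consider the first case, with $t,t'$ fixed and $l$ regular for $t'$. Then $4s\le|i'-t'|\le2^{l+1}$, and
\begin{equation}\label{e:coincide}
 |(X_{i'}-X_{t'})-(X_i-X_t)|<a .
\end{equation}
In terms of the data at $t'$, the vector $X_i-X_t$ is a function of the past. The vector $X_{i'}-X_{t'}$ is, up to sign, a sum of three links plus a function of the past or of the tail.

Let $\ell$ be the least length of the six links. By \eqref{e:three}, under $\Pb^*$ the event \eqref{e:coincide} has conditional probability at most $1/(6\ell^3)$, given the past, the tail and the lengths. On $G_l$ we may pass from $\Pb^*$ to $\Pb$ at the cost of a factor two. Regularity gives $\rho_l\le A_0\ell$, and there are $2\cdot4^l$ pairs $(i,i')$.

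The second case is the same, using the reversed data at $t$. Therefore
\begin{equation}\label{e:add}
 \Eb\big((n_{l+1}-n_l)\rho_l^3;\ l\notin S\big)\le2A_0^3\,4^l .
\end{equation}

\emph{Irregular scales.} Condition on the chain and on the cube containing $X_{t'}-X_t$. Then $(t,t')$ is uniform among the $n_j$ pairs belonging to that cube. Reveal the products $B_l(t)\times B_l(t')$ in decreasing order of $l$. At each stage there are four sub-products, and each is chosen with probability proportional to the number of these pairs that it contains. So the conditional expectation of $n_{l+1}/n_l$ is at most four. It follows that
\[
 \Eb\prod_{l\in S'}\frac{n_{l+1}}{n_l}\le4^{|S'|}
\]
for every deterministic $S'\subset[0,j)$. Let $\Pi_l$ be the maximum of this product over all $S'\subset[l,j)$ with $|S'|\le2(j-l)/\Lambda$. By \eqref{e:Lambda},
\begin{equation}\label{e:mult}
 \Eb\,\Pi_l\le2^{\kappa(j-l)} .
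\end{equation}

\emph{Conclusion.} Suppose that $t$ and $t'$ are $j$-good. Then $|S\cap[l,j)|\le2(j-l)/\Lambda$ for all $l$. Since $n_0=1$, iteration gives
\begin{equation}\label{e:iterate}
 n_j\le\Pi_0+\sum_{l<j,\ l\notin S}(n_{l+1}-n_l)\,\Pi_l .
\end{equation}
By \eqref{e:add}, \eqref{e:mult} and Markov's inequality, outside an event of probability $C/A$ we have
\[
 \Pi_l\le A\,2^{2\kappa(j-l)}\ \ \text{for all }l,\qquad
 (n_{l+1}-n_l)\rho_l^3\le AA_0^3\,4^l2^{\kappa(j-l)}\ \ \text{for all }l\notin S .
\]
By \eqref{e:good}, $4^l\rho_l^{-3}\le2^{-4\kappa(j-l)}4^j\rho_j^{-3}$. Thus the term with index $l$ in \eqref{e:iterate} is at most $A^2A_0^3\,2^{-\kappa(j-l)}4^j\rho_j^{-3}$. Since $\rho_0=1$, the same inequality gives $\Pi_0\le A\,4^j\rho_j^{-3}$. Summation completes the proof.
\end{proof}

\section{Forcing a contact}\label{s:contact}

We now assemble these estimates to contradict \eqref{e:hyp}. Two blocks supply a large set of differences. A third block, lying between them, supplies enough slack to bring them together. The next lemma describes the effect of slack.

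\begin{lemma}\label{l:slack}
Let $W$ be the sum of $n$ independent uniformly oriented vectors. Suppose that each has length at most $R$, and that their total length is at least $33R$. Then the law of $W$ dominates $c\,10^{-n}R^{-3}$ times Lebesgue measure on the ball $\{|x|\le R\}$, where $c>0$ is an absolute constant.
\end{lemma}

\begin{proof}
Form three disjoint groups of vectors, each of total length in $[10R,11R]$. A vector makes an angle of cosine at least $4/5$ with a fixed direction with probability $1/10$. If this happens for all vectors in a group, their sum has length in $[8R,11R]$.

Add the remaining vectors one at a time. Each makes an angle of at least $2\pi/3$ with the current sum with probability $1/4$. If this always happens, their sum has length at most $R$.

Thus the four sums have lengths in the stated ranges with probability at least $10^{-n}$. Given these lengths, the four sums are independent and uniformly oriented. By \eqref{e:two}, the sum of the first two has density at least $cR^{-3}$ on $6R\le|x|\le13R$. Subtracting the other two from a point of the ball $\{|x|\le R\}$ always gives a point of this shell.
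\end{proof}

\emph{Choice of blocks.} Let $\phi_k$ be the fraction of $j$-good times in $[km,(k+1)m)$. This sequence is stationary, and $\EE\phi_0\ge p$ by Lemma~\ref{l:good}. Fix a power of two $M\ge6/p^3$. By Jensen's inequality,
\[
 \EE\Big(M^{-1}\sum_{0\le k<M}\phi_k\Big)^3\ge p^3 ,
\]
and terms with a repeated index contribute at most $3/M$. Hence there are $k_1<k_2<k_3$ in $[0,M)$ with $\EE\,\phi_{k_1}\phi_{k_2}\phi_{k_3}\ge p^3/2$.

Let $B^1,B^2,B^3$ be the corresponding $j$-blocks, and let $\tau_1,\tau_2,\tau_3$ be independent uniform times in them. All three times are $j$-good with probability at least $p^3/2$.

\emph{Choice of joints.} Let $k$ be a large constant, and put
\[
 s=2^{-k}m,\qquad u=1+\max B^1,\qquad v=\min B^3-s,\qquad r=r_j(u).
\]
Place joints at $u,u+s,\dots,v$. For a sufficiently large $K$ in Definition~\ref{d:joints}, the block $B^1$ lies in the past and $B^3$ lies in the tail. There are at most $M2^k$ links. Except with probability $2^{-k}$, the time $\tau_2$ lies in the time interval of a link, which we call $Y$.

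There is a constant $A$, \emph{independent of $k$}, such that each of the following fails with probability at most $p^3/30+o(1)$:
\begin{enumerate}
\item[(1)] $|X_{\tau_1}-X_u|+|X_{\tau_3}-X_v|+a\le Ar$;
\item[(2)] if $\tau_1$ and $\tau_3$ are $j$-good, then $n_j(\tau_1,\tau_3)\le Am^2r^{-3}$;
\item[(3)] every link has length at most $Ar$;
\item[(4)] if $\tau_2$ is $j$-good and $Y$ is defined, then $|Y|\ge2^{-\theta'k}r/A$.
\end{enumerate}
Indeed, (1) follows from Proposition~\ref{p:size}(i), and (2) follows from Propositions~\ref{p:count} and~\ref{p:size}(ii). For (3), use \eqref{e:link} to compare the longest link with $|X_v-X_u|$, and then use Proposition~\ref{p:size}(i). For (4), use Proposition~\ref{p:size}(iii) at scale $j-k$, then \eqref{e:good}, and then Proposition~\ref{p:size}(ii).

Put $\delta=p^3/8$. Since $\theta'<1$, we may fix $k$ so large that
\[
 2^{-k}\le p^3/30,\qquad \delta\,2^{(1-\theta')k}\ge33A^2 .
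\]
For large $N$, with probability at least $2\delta$, the three times are $j$-good, $Y$ is defined, and (1)--(4) hold. So, with probability at least $\delta$ over the scale and the chain, this happens for at least a fraction $\delta$ of the triples $(\tau_1,\tau_2,\tau_3)$.

\emph{A large target.} Consider such a scale and chain. Let $Z$ be the union of the open balls of radius $a$ centred at the points
\[
 (X_{i'}-X_v)+(X_u-X_i),\qquad i\in B^1,\ i'\in B^3 .
\]
At least $\delta m^2$ pairs satisfy (1) and the bound in (2). Their differences therefore occupy at least $\delta r^3/A$ distinct cubes. After translation by $X_u-X_v$, each of these cubes lies in $Z\cap\{|x|\le Ar\}$. Also, at least $\delta2^k$ links satisfy the bound in (4). Hence
\begin{equation}\label{e:event}
 \mathrm{vol}\big(Z\cap\{|x|\le Ar\}\big)\ge\frac{\delta a^3r^3}{8A},\qquad
 \max_l|Y_l|\le Ar,\qquad
 \sum_l|Y_l|\ge33Ar .
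\end{equation}

The event that \eqref{e:event} holds for some $r\ge1$ depends only on the past, the tail and the lengths of the links. Its probability is thus unchanged under $\Pb^*$, and is at least $\delta$ on average over the scale.

\emph{The contradiction.} There is a contact between $B^1$ and $B^3$ exactly when $-\sum_lY_l\in Z$. Under $\Pb^*$, condition on the past, the tail and the lengths, and suppose that \eqref{e:event} holds. Lemma~\ref{l:slack}, with $R=Ar$, shows that a contact has conditional probability at least
\[
 c_0=c\,10^{-M2^k}\,\frac{\delta a^3}{8A^4}>0 .
\]
By Corollary~\ref{c:joints} and Proposition~\ref{p:joint},
\[
 \PP(\text{there is a contact between }B^1\text{ and }B^3)\ge c_0\delta-o(1).
\]
On the other hand, \eqref{e:E2} and \eqref{e:flat} bound this probability by
\[
 g^{-1}\,\EE\big(\Ecal(Mm)-\Ecal(m/2)\big)=o(1),
\]
and for $g=\infty$ the probability is zero. So \eqref{e:hyp} is impossible. This proves Theorem~\ref{t:bulk}, and by Section~\ref{s:half} it proves Theorem~\ref{t:main}. \qed

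\end{document}
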